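\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\Pb}{\overline{\mathbb P}}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\En}{\mathcal E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title{Effective resistances for percolation of planar Gaussian free fields\\ and log-correlated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

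\begin{document}
\maketitle

\begin{abstract}
We prove that level-set clusters of the two-dimensional discrete Gaussian free field have resistance exponent zero. With overwhelming probability, and simultaneously for all levels, any two points that are connected in the bulk of a box of size $N$ are at effective resistance $N^{o(1)}$. Hence random walk on these clusters has walk dimension two, and all chemical distances are at most $N^{1+o(1)}$. The resistance bound extends to a class of log-correlated fields with no Markov property and, with positive probability, to annulus crossings of the critical random walk loop soup. We also show that the number of disjoint open crossings is $N^{o(1)}$ but is not tight. The proof combines a four-arm estimate, minimal spanning trees and planar duality for resistances.
\end{abstract}

\section{Introduction}

Let $V_N=[-N,N]^2\cap\Z^2$. Let $\eta_N$ be the discrete Gaussian free field (GFF) on $V_N$ that vanishes on $\partial V_N$ and has as covariance one quarter of the Green's function of simple random walk. For $\lambda\in\R$ we regard the level set $\mathcal H_{N,\lambda}=\{v:\eta_N(v)\le\lambda\}$ as an induced subgraph of $\Z^2$. We write $D_{N,\lambda}$ for its graph distance, or chemical distance, and $R_{N,\lambda}$ for its effective resistance when each edge is a unit resistor.

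Ding and Li \cite{DL} discovered that, with non-vanishing probability, $\mathcal H_{N,\lambda}$ crosses a macroscopic annulus by a path of length $N^{1+o(1)}$, even though it has holes on all scales. We prove the stronger statement that its clusters conduct electricity as well as the full lattice does, up to a factor $N^{o(1)}$. An event is said to hold \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(N^{-\chi})$ for every $\chi>0$.

\begin{theorem}\label{thm-gff}
For any $0<\beta<1$ and $\delta>0$ the following holds w.o.p. For every $\lambda\in\R$ and all $u,v$ joined by a path in $\mathcal H_{N,\lambda}\cap V_{\beta N}$,
\[
R_{N,\lambda}(u,v)\le N^{\delta}\qquad\text{and}\qquad D_{N,\lambda}(u,v)\le N^{1+\delta}.
\]
\end{theorem}

The second bound follows from the first, since in any finite graph the Nash-Williams inequality gives
\begin{equation}\label{eq-NW}
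D(u,v)^2\le R(u,v)\cdot\#\{\text{edges}\}.
\end{equation}
Unlike a bound on distances, the resistance bound determines the speed of random walk. Let $|\cdot|$ be the $\ell_\infty$-norm and $B(x,r)=\{y\in\Z^2:|y-x|\le r\}$.

\begin{cor}\label{cor-walk}
For any $0<\beta<1$ and $\delta>0$ the following holds w.o.p. Let $\lambda\in\R$, $d\ge2$ and $B(u,d)\subseteq V_{\beta N}$, and suppose that $u$ is connected to $\partial B(u,d)$ in $\mathcal H_{N,\lambda}$. Then the expected time for simple random walk on $\mathcal H_{N,\lambda}$ to go from $u$ to $\partial B(u,d)$ lies between $cd^2/\log d$ and $d^2N^\delta$, where $c>0$ is absolute.
\end{cor}

Next, fix $0<\alpha<\beta<1$, and let $\mathcal M_{N,\lambda}$ be the maximal number of vertex-disjoint paths in $\mathcal H_{N,\lambda}$ from $\partial V_{\alpha N}$ to $\partial V_{\beta N}$. It was asked in \cite[Question 5]{DL} whether this number is tight. The answer is no.

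\begin{theorem}\label{thm-disjoint}
For any $\lambda\in\R$ and $\delta>0$ we have $\mathcal M_{N,\lambda}\le N^\delta$ w.o.p. Moreover, there is $c>0$ such that $\P(\mathcal M_{N,\lambda}\ge c\log N)\ge c$ for all large $N$.
\end{theorem}

Let $\mathcal L_{1/2,N}$ be the graph of edges traversed by the random walk loop soup in $V_N$ at the critical intensity $1/2$, as defined in \cite{DL}.

\begin{theorem}\label{thm-soup}
There is $c>0$ such that for any $\delta>0$ and all large $N$, the effective resistance in $\mathcal L_{1/2,N}$ between $\partial V_{\alpha N}$ and $\partial V_{\beta N}$ is at most $N^\delta$ with probability at least $c$.
\end{theorem}

Our resistance bound does not rely on the Markov property, and we prove it in the following generality. For $k\ge0$ let $\xi_k(x)=\sum_{y\in\Z^2}q_k(x-y)\cdot W_k(y)$, where the $W_k(y)$ are independent finite-dimensional standard Gaussian vectors. We call $(\xi_k)$ a \emph{regular decomposition} if for some $K\ge1$ and all $k$:
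\begin{itemize}
\item[(L1)] $q_k$ is supported in $B(0,K2^k)$, and the law of $\xi_k$ is invariant under the symmetries of $\Z^2$;
\item[(L2)] for $j=0,1,2$, each discrete partial derivative of $\xi_k$ of order $j$ has variance at most $K4^{-jk}$;
\item[(L3)] $\sum_{j\le k}|\hat q_j(\theta)|^2\ge K^{-1}(|\theta|^2+4^{-k})^{-1}$ for $\theta\in[-\pi,\pi]^2$, where $|\hat q_j|$ is the Euclidean norm of the Fourier transform.
\end{itemize}
We put $\phi_k=\xi_0+\dots+\xi_k$ and $n=\lceil\log_2N\rceil$. A function $g:\Z^2\to\R$ is \emph{admissible} if it is Lipschitz with constant $n^2/N$.

\begin{theorem}\label{thm-main}
For any regular decomposition and any $\kappa,\delta\in(0,1)$ the following holds w.o.p. Let $g$ be admissible, let $\lambda\in\R$, and let $P\subseteq V_N$ be a path of diameter $d$ in $\{\phi_n+g\le\lambda\}$. Then in the part of $\{\phi_n+g\le\lambda\}$ within distance $\kappa d$ of $P$, the endpoints of $P$ are at effective resistance at most $N^\delta$ and at graph distance at most $dN^\delta$.
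\end{theorem}

\begin{remark}
The function $g$ may depend on $\phi_n$. The bulk of the GFF is one example (Lemma~\ref{lem-gff}). Others are the lattice versions of $\star$-scale invariant fields, $q_k(x)=2^{-k}\varrho(2^{-k}x)$, where $\varrho\ge0$ is smooth, radial, supported in the open unit disk and positive at $0$. One may also multiply each $\xi_k$ by an arbitrary number in $[1/2,2]$. For this class, Theorem~\ref{thm-main} gives a positive answer, at every level, to the universality question \cite[Question 6]{DL}.
\end{remark}

\subsection{Background and related works}

The bound in \cite{DL} is $Ne^{(\log N)^\chi}$ for any $\chi>1/2$, and comes from the Markov property together with Makarov's theorem. Ding and Wirth \cite{DW} used an exploration martingale to improve it to $N(\log N)^{1/4}$ on the metric graph, with high probability given a crossing of a slightly larger annulus. Bi, Gao and Li \cite{BGL} indicate how to obtain this for the discrete field. For one annulus and one level of the GFF, these estimates on the distance are more precise than ours. We know of no earlier polynomial improvement on the trivial inequality $R_{N,\lambda}\le D_{N,\lambda}$, whose right side is at least of order $N$ for macroscopically separated points.

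Since an annulus is crossed with probability bounded away from $0$ and $1$ \cite{DL,BGL}, it is natural to compare $\mathcal H_{N,\lambda}$ with critical Bernoulli percolation. There the resistance grows polynomially and the walk is subdiffusive; see \cite{Kesten} and the recent work \cite{DMMY}. Our exponents are instead those of supercritical percolation \cite{Barlow}. On the other hand, Theorem~\ref{thm-disjoint} shows that removing $N^{o(1)}$ vertices destroys all crossings, which is very far from supercritical behavior.

The closest result on resistances is due to Biskup, Ding and Goswami \cite{BDG}. They proved subpolynomial bounds for the network with conductances $e^{t(\eta(x)+\eta(y))}$, using that this network is essentially self-dual. A level set has no such symmetry: its dual is a network in which the holes are superconductors.

\subsection{Discussion of the main proof ingredients}

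\noindent{\bf A four-arm estimate.} We show that two distinct clusters cross an annulus of aspect ratio $M$ with probability at most $M^{-2+o(1)}$. For the critical loop soup, four-arm estimates were obtained in \cite{GNQ} through conformal invariance. Our argument only uses that shifting the field by a constant on a box has bounded Cameron--Martin cost on every scale; see \cite{MV} for related uses of such shifts. We count mergers of clusters in the spirit of \cite{AKN,BK}. The required tightness of crossing levels is deduced from the RSW theorem of \cite{KST} and the OSSS inequality \cite{OSSS}, applied to all scales of the noise at once as in \cite{Mui}. The device of finding one good annulus among many is borrowed from work on Liouville metrics \cite{GM}.

\medskip
\noindent{\bf Minimal spanning trees.} We replace an open path by the path with the same endpoints in a minimal spanning tree. Around each edge of this path whose height is within $\gamma\log N$ of the maximum, $\gamma$ being small, there are four arms at nearly equal levels on most scales. This link between spanning trees and near-critical four-arm events is familiar from Bernoulli percolation \cite{GPS}. Since the four-arm exponent is at least $2$, there are very few such edges. So any open path can be replaced by one made of $N^\delta$ pieces, each lying far below the level $\lambda$.

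\medskip
\noindent{\bf Duality for resistances.} Along each piece we construct a flow of small energy that stays in the level set. For this we penalize the field by the quadratic weight $\exp(Q\phi^2/\log N)$, with $Q$ large. Over a short range of scales this weight is close to the exponential of a linear function of the field, to which the duality argument of \cite{BDG} applies. We replace the RSW theory of \cite{BDG} by a stretching argument, which resembles the use of approximate conformal invariance in \cite{DDDF}.

\subsection{Open problems}

Our method identifies exponents and gives no rate in the factors $N^{o(1)}$.

\begin{question}
What are the orders of $R_{N,\lambda}(\partial V_{\alpha N},\partial V_{\beta N})$ and $\mathcal M_{N,\lambda}$, given that a crossing exists? In particular, are they polylogarithmic?
\end{question}

\begin{question}
Does random walk on a macroscopic cluster have a scaling limit?
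\end{question}

The percolation dimension problem recalled in \cite{DL} is not settled here, since there is no level to shift in that model.

\begin{question}
Do chemical distances have dimension one in subcritical loop soup clusters, and in the trace of planar random walk?
\end{question}

\section{Estimates for log-correlated fields}

We fix a regular decomposition. Constants $c,C>0$ may depend on $K$ and on the parameters fixed in each statement, but never on the scale or the level. Let $A(x,r,R)=\{y:r\le|y-x|\le R\}$; we omit $x$ from this and similar notation when $x=0$. A \emph{crossing} of an annulus is a path in it that joins its two boundaries, and a \emph{circuit} is a cycle in it that surrounds the center. In Sections 2 and 3 the parameters $r,s,R,M,L,D$ are powers of two and are at least $2$.

To treat vertex level sets and loop soups together, we work with edges. Fix $\sigma\ge0$, and let $Z_e$ be standard Gaussian vectors in $\R^2$, independent of each other and of the noise $W$. For $e=\{x,y\}$ and a function $f$ put
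\[
Y_e(f)=\tfrac12\big(f(x)+f(y)\big)+\tfrac12\sqrt{(f(x)-f(y))^2+\sigma^2\|Z_e\|_2^2}.
\]
This has the law of the maximum of a Brownian bridge from $f(x)$ to $f(y)$ of duration $\sigma^2$. It is nondecreasing in $f$ and in $\|Z_e\|_2$, and $Y_e(f+c)=Y_e(f)+c$. The edge $e$ is \emph{$a$-open} if $Y_e\le a$. We will prove Theorem~\ref{thm-main} for $\lambda$-open paths and the graph of $\lambda$-open edges, for any $\sigma$. The statement in the introduction is the case $\sigma=0$.

By (L2) and Gaussian tails, the following hold w.o.p.\ throughout $V_{10N}$, for all $l\le k\le n$:
\begin{equation}\label{eq-crude}
\begin{gathered}
|\phi_k|\le n^{7/6},\qquad \|Z_e\|_2\le n^{2/3},\qquad |\xi_l+\dots+\xi_k|\le n^{2/3}\ \text{ if }k-l\le n^{1/4},\\
|(\phi_k-\phi_l)(x)-(\phi_k-\phi_l)(y)|\le n^{2/3}\ \text{ if }|x-y|\le100\cdot2^l.
\end{gathered}
\end{equation}
By (L2), Dudley's bound and Gaussian concentration,
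\begin{equation}\label{eq-grad}
\E e^{G_{j,x}}\le C,\qquad\text{where }G_{j,x}=2^j\max_{B(x,2^j)}|\nabla\xi_j|.
\end{equation}

\subsection{Shifting the field}

Fix $k$ and a finitely supported function $f$. Define $h_j$ by $\hat h_j=\overline{\hat q_j}\hat f/\sum_{i\le k}|\hat q_i|^2$, and let $\N(f)=\sum_{j\le k}\sum_yh_j(y)\cdot W_j(y)$. Then $\N$ is linear, $\cov(\phi_k(x),\N(f))=f(x)$, and (L3) gives
\begin{equation}\label{eq-norm}
\|f\|^2:=\var\N(f)\le C\sum_x\big(|\nabla f(x)|^2+4^{-k}f(x)^2\big).
\end{equation}
In particular, a bump function of height one on any scale $O(2^k)$ has bounded norm. Tilting by $\exp(\N(f)-\|f\|^2/2)$ adds $f$ to $\phi_k$. Writing $\Phi$ for the normal distribution function and $\Theta_t(p)=\Phi(\Phi^{-1}(p)+t)$, we get
\begin{equation}\label{eq-CM}
\P(\phi_k+f\in E)\le\Theta_{\|f\|}\big(\P(\phi_k\in E)\big).
\end{equation}
Here and below, events may also involve the $Z_e$. Note that $\Theta_t(p)\le p+t$, that $\Theta_t(p)\le C_{t,\delta}\,p^{1-\delta}$, and that $\Theta_t(p)<1$ for $p<1$.

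For an event $E$ that depends only on a box $B(x,r)$, define
\[
\Pb_r(E)=\sup\{\P(\phi_k+c\in E):c\in\R,\ 2^k\ge r\}.
\]
We drop the subscript when $r$ is the outer radius in the definition of $E$. If $g$ is $(t/r)$-Lipschitz on $B(x,r)$ and $2^k\ge r$, then $g-g(x)$ agrees on that box with a function of norm at most $Ct$. Hence
\begin{equation}\label{eq-transfer}
\P(\phi_k+g\in E)\le\Theta_{Ct}\Big(\sup_c\P(\phi_k+c\in E)\Big).
\end{equation}
Conditioning on the scales above $r$ and using \eqref{eq-grad}, we obtain a \emph{transfer principle}: if $\sup_c\P(\phi_k+c\in E)$ is small for $2^k=r$, then $\Pb(E)$ is small. The same holds with ``bounded away from one'' in place of ``small''. Both statements are uniform in $E$ and $r$.

The next lemma serves as our Russo formula.

\begin{lemma}\label{lem-russo}
Let $H=H(\phi_k,Z)\in[0,1]$ be nondecreasing in the values of the field on a finite set $S$, and let $\mathcal I(f)=\E[H\N(f)]$. If $f\ge0$ is supported in $S$, then $0\le\mathcal I(f)\le\|f\|$. If also $T\|f\|\le t$, then for every $y>0$,
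\[
\E\big[H(\phi_k+Tf)-H(\phi_k-Tf)\big]\le2Te^{t(y+t)}\mathcal I(f)+e^{-y^2/2}.
\]
\end{lemma}
\begin{proof}
Let $G=\N(f)/\|f\|$. Condition on $Z$ and on $\phi_k-Gf/\|f\|$, which are independent of $G$. Then $H=h(G)$ with $h$ nondecreasing, so $\mathcal I(f)=\|f\|\,\E\int\Phi'(z)\,dh(z)\in[0,\|f\|]$. The left side of the desired inequality equals $\E\int\P(|G-z|\le T\|f\|)\,dh(z)$. The integrand is at most $2T\|f\|e^{t(y+t)}\Phi'(z)$ if $|z|\le y+t$, and at most $e^{-y^2/2}$ otherwise.
\end{proof}

\subsection{Decoupling across scales}

\begin{lemma}\label{lem-dec}
Let $r_1\ge\dots\ge r_m$ be powers of two, none repeated more than $J$ times, and let $L\ge4K$. Let $A_i\subseteq B(x_i,r_i)$ satisfy $A_i\cap B(x_j,Lr_j)=\emptyset$ for $i<j$. Suppose that $E_i$ depends only on $A_i$ and that $\Pb_{r_i}(E_i)\le p$. Then for $0<\delta<1$ and $2^k\ge r_1$,
\[
\P\Big(\phi_k\in\bigcap_iE_i\Big)\le\big(\Theta_C(p)^{1-\delta}+Ce^{-c\delta L/J}\big)^m,
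\]
where $c$ and $C$ depend only on $K$.
\end{lemma}
\begin{proof}
Let $k_j$ be the largest integer with $k_j\le k$ and $2^{k_j}\le Lr_j/(4K)$, so that $2^{k_j}\ge r_j$. Let $S_j$ be the event that $|\nabla(\phi_k-\phi_{k_j})|\le1/r_j$ on $B(x_j,r_j)$.

Consider the noise variables that influence $\phi_{k_j}$ on $B(x_j,r_j)$, together with the $Z_e$ in that box. They have no effect outside $B(x_j,Lr_j)$. Thus they affect neither $E_i$ for $i<j$ nor $S_i$ for $i\le j$. Given all other variables, \eqref{eq-transfer} bounds the probability of $E_j\cap S_j$ by $\Theta_C(p)$. Hence, for every $I\subseteq\{1,\dots,m\}$,
\[
\P\Big(\bigcap_{i\notin I}E_i\cap S_i\Big)\le\Theta_C(p)^{m-|I|}.
\]

If $S_i$ fails then $\sum_lw_{l,i}G_{l,x_i}\ge1$, where $w_{l,i}=r_i2^{-l}\1_{k_i<l\le k}$. With $t=L/(8KJ)$ we have $t\sum_iw_{l,i}\le1$ and $t\sum_lw_{l,i}\le1$. H\"older's inequality for each $l$, independence across $l$ and \eqref{eq-grad} give $\E\exp(t\sum_{i\in I}\sum_lw_{l,i}G_{l,x_i})\le C^{|I|}$. So
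\[
\P\Big(\bigcap_{i\in I}S_i^c\Big)\le(Ce^{-t})^{|I|}.
\]
Take the geometric mean of the two displayed bounds with weights $1-\delta$ and $\delta$, and sum over $I$.
\end{proof}

\begin{cor}\label{cor-scales}
Suppose that for $r\le s\le R/2$ the event $E_s$ depends only on $A(x,s,2s)$ and $\Pb(E_s)\le p<1$. Then $\Pb(\bigcap_sE_s)\le C_p(r/R)^{\chi(p)}$, where $\chi(p)>0$ and $\chi(p)\to\infty$ as $p\to0$.
\end{cor}
\begin{proof}
Apply the lemma with $\delta=1/2$ to the scales $s=r(4L)^i$. For large $L$, the base of the power in the lemma is less than one. It is at most $Ce^{-cL}$ if in addition $p$ is small, which gives an exponent of order $L/\log L$.
\end{proof}

\section{Four-arm estimates}

Let $\A(x,r,R;b,a)$ be the event that $A(x,r,R)$ has two $b$-open crossings that are not joined by an $a$-open path in this annulus. Two sets with a common vertex count as joined. Under $\Pb$ only the difference $\eps=b-a$ matters, and we then write $\A_\eps(r,R)$. For $\eps=0$ this is the usual four-arm event. It becomes more likely as $\eps$ increases.

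\begin{prop}\label{prop-four}
The following hold uniformly in $r$.
\begin{itemize}
\item[(i)] For every $\delta>0$ we have $\Pb(\A_0(r,Mr))\le C_\delta M^{-2+\delta}$.
\item[(ii)] For every $\delta>0$ and every $M$ there is $\eps>0$ with $\Pb(\A_\eps(r,Mr))\le C_\delta M^{-2+\delta}$.
\item[(iii)] There is $c>0$ with $\Pb(\A_{-1/2}(r,Mr))\le CM^{-2-c}$.
\end{itemize}
\end{prop}

Part (ii) is the input for Theorem~\ref{thm-main}. Part (iii) is needed only for Theorem~\ref{thm-disjoint}.

\subsection{Crossing levels: a preliminary estimate}

Let $X_{\rm arm}$ and $X_{\rm circ}$ be the least levels at which $A(x,s,2s)$ has an open crossing and an open circuit, respectively. We call $(x,s)$ \emph{$T$-good} if $X_{\rm circ}-X_{\rm arm}\le T$. This will be used as follows. Suppose that $(x,s)$ is $T$-good and that its annulus has an $a$-open crossing but no $a$-open circuit. Then raising the field by $T$ on the annulus destroys all $a$-open crossings, while lowering it by $T$ creates an $a$-open circuit.

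\begin{lemma}\label{lem-good}
As $T\to\infty$, we have $\sup_s\Pb((0,s)\text{ is not $T$-good})\to0$.
\end{lemma}
\begin{proof}
{\bf Step 1: positive association.} Let $2^k=2s$. The covariance of $\xi_j(0)$ and $\xi_j(x)$ vanishes unless $|x|\le2K2^j$, and it is always at least $-C|x|^24^{-j}$. So all covariances of $\phi_k$ are at least $-C$. Let $\phi^+=\phi_k+C_1U$, with $U$ an independent standard Gaussian and $C_1$ large. This field has nonnegative covariances, so it is positively associated by Pitt's theorem \cite{Pitt}. Therefore the $a$-open edges for $\phi^+$ form a positively associated percolation with all the symmetries of $\Z^2$.

For every such percolation, \cite[Theorem 1]{KST} states the following: if a $4s\times s$ rectangle is crossed in the short direction with probability $p$, then it is crossed in the long direction with probability at least $\psi(p)$. Here $\psi$ is a universal increasing homeomorphism of $[0,1]$. The annulus $A(s,2s)$ is the union of four such rectangles. A crossing of it contains a short crossing of one of them, and long crossings of all four produce a circuit.

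Distinguishing the cases $p\ge1/2$ and $p<1/2$, we see that at any level, with probability at least $c$, the annulus has an open circuit or has no open crossing. By \eqref{eq-CM} and the transfer principle, the complementary event has $\Pb$-probability at most $1-c'$. Corollary~\ref{cor-scales} now gives
\begin{equation}\label{eq-two}
\Pb\big(A(r,R)\text{ has an open crossing and no open circuit}\big)\le C(r/R)^c.
\end{equation}

{\bf Step 2: a covariance bound.} We continue to work with $\phi^+$. Let $X$ be the least level at which $[-s/2,s/2]\times[-2s,2s]$ is crossed horizontally. For $\omega\in B(s)$ and a fixed level $a$, let $F_\omega$ be the event that $Q_\omega=\omega+[-2s,2s]\times[-s/2,s/2]$ has an $a$-open horizontal crossing. Then $F_\omega\subseteq\{X\le a\}$. By positive association,
\[
\cov(\1_{F_\omega},-X)=\int\cov(\1_{F_\omega},\1_{X\le b})\,db\ge\P(F_0)\,\E(X-a)_+.
\]
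We bound the left side by the two-function OSSS inequality \cite[Section 3.3]{OSSS}. On a product space, if an algorithm determines $F_\omega$ and queries coordinate $i$ with probability $\delta_i$, then
\[
|\cov(\1_{F_\omega},X)|\le\sum_i\delta_i\,\E|X-X^{(i)}|,
\]
where $X^{(i)}$ is obtained by resampling coordinate $i$. Our coordinates are $U$, the $Z_e$, and for each $j\le k$ the restrictions of $W_j$ to the blocks of a partition of $\Z^2$ into squares of side $2^j$.

The algorithm is the usual exploration of the interface in $Q_\omega$ from a corner. Each edge it examines is adjacent to an open path and to a closed dual path, both leading to $\partial Q_\omega$. If $\omega$ is uniform, a given block of scale $j$ is within distance $C\sqrt{2^js}$ of $\partial Q_\omega$ with probability $O(\sqrt{2^j/s})$. By \eqref{eq-two}, the block is therefore queried with average probability at most $C(2^j/s)^c$. The same bound with $j=0$ holds for each $Z_e$.

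The variable $X$ is a Lipschitz function of $(\phi^+,Z)$, whose finite-dimensional laws have densities. Almost surely $\partial_xX\ge0$, $\sum_x\partial_xX=1$ and $\sum_e\|\nabla_{Z_e}X\|_2\le\sigma$. Let $\zeta$ be the contribution to the field of one block of scale $j$. It is supported in a box $B^+$ of radius $C2^j$, and $\E\max|\zeta|\le C$ by (L2) and Dudley's bound. Interpolate between $\zeta$ and an independent copy $\zeta'$ by $\zeta\cos t+\zeta'\sin t$. At each $t$, this field and its $t$-derivative are independent copies of $\zeta$. Hence
\[
\E|X-X^{(i)}|\le\frac\pi2\,\E\max|\zeta|\cdot\E\sum_{x\in B^+}\partial_xX.
\]
So the influences $\E|X-X^{(i)}|$ of all blocks of one scale have a bounded sum. The same is true for the $Z_e$ and for $U$. Averaging over $\omega$ and summing over $j$, we obtain
\begin{equation}\label{eq-osss}
\P(F_0)\,\E(X-a)_+\le C.
\end{equation}

{\bf Step 3: conclusion.} Given $p>0$, choose $a$ with $\P(X<a)\le p\le\P(X\le a)$. Then $\P(F_0)\ge\psi(p)$, and \eqref{eq-osss} gives $\P(X>a+T)\le C/(T\psi(p))$. For large $T$, a long crossing at level $a+T$ thus has probability at least $1-p$. Consequently $X_{\rm arm}\ge a$ and $X_{\rm circ}\le a+T$ with probability at least $1-8p$. Goodness is unaffected by adding a constant to the field, so the transfer principle finishes the proof.
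\end{proof}

\subsection{Counting clusters: proof of Proposition~\ref{prop-four}(i)}

Fix a level. Let $\K(r,R)$ be the number of open clusters of the graph $A(r,R)$ that contain a crossing. Let $\K^\circ(r,R)\le\K(r,R)$ be the number of open clusters of $B(R)$ that contain a crossing of $A(r,R)$.

\begin{lemma}\label{lem-merge}
Let $2Mr\le R\le2^k$. For $x\in r\Z^2\cap B(Mr/2)$, let $\nu(x)$ be the number of open clusters of $B(R)\setminus B(x,r-1)$ that join $\partial B(x,r)$ to $\partial B(R)$. Then for the field $\phi_k$ and all $\ell\ge1$ and $0<\delta<1$,
\[
\sum_x\E\big[(\nu(x)-1)_+;\ \K(Mr,R)\le\ell\big]\le C_\delta\,\ell M^\delta.
\]
\end{lemma}
\begin{proof}
Since $\nu(x)\le\K(Mr,R)$, we may assume that $M$ is large. By Lemma~\ref{lem-good} and Corollary~\ref{cor-scales}, we can choose $T$ so that a given $x$ has no $T$-good scale $s\in[r,rM^{\delta/4}]$ with probability at most $CM^{-2}$. Points with no good scale contribute at most $C\ell$ to the sum.

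Put $H=\ell^{-1}\K^\circ(Mr,R)\1_{\K(Mr,R)\le\ell}$. Changing the field in $B(Mr-1)$ does not affect the annulus $A(Mr,R)$. It only changes which crossing clusters of this annulus are joined through the inside. So $H$ is nondecreasing in the field on $B(Mr-1)$.

Let $f_{x,s}$ be a bump function equal to one on $B(x,2s)$ and supported in $B(x,3s)$. Suppose that $\nu(x)\ge2$ and that $(x,s)$ is $T$-good. In each cluster counted by $\nu(x)$, choose a crossing of $A(Mr,R)$. For the field $\phi_k+Tf_{x,s}$ no two of these are joined in $B(R)$, because a joining path would have to enter $B(x,r)$ and hence cross $A(x,s,2s)$. For $\phi_k-Tf_{x,s}$ they are all joined through a circuit. Therefore
\[
(\nu(x)-1)\1_{\K(Mr,R)\le\ell}\le\ell\big[H(\phi_k+Tf_{x,s})-H(\phi_k-Tf_{x,s})\big].
\]
Let $F$ be a bump function equal to one on $B(3Mr/4)$ and supported in $B(Mr-1)$. For each $s$ we have $\sum_xf_{x,s}\le CM^{\delta/2}F$, and so $\sum_x\mathcal I(f_{x,s})\le CM^{\delta/2}$. Apply Lemma~\ref{lem-russo} with $y=2\sqrt{\log M}$, and sum over $x$ and over the $O(\log M)$ values of $s$. The total is at most $\ell M^{\delta/2+o(1)}$.
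\end{proof}

\begin{lemma}\label{lem-tight}
As $\ell\to\infty$, we have $\sup_R\Pb(\K(R/2,R)\ge\ell)\to0$.
\end{lemma}
\begin{proof}
Cover $\partial B(3R/4)$ by $C_0$ boxes of radius $R/64$ centered on it. This bounds $\K(R/2,R)$ by a sum of $C_0$ translates of $\K^\circ(R/64,R/8)$. It therefore suffices to bound $\tau_R(\ell)=\Pb(\K^\circ(R/8,R)\ge\ell)$, which vanishes for $\ell>R$.

Let $\ell\le R$ be large. Let $M$ be the largest power of two below $\sqrt\ell$, and set $r=R/(2M)$. Each cluster counted by $\K^\circ(R/8,R)$ meets at least $cM$ of the boxes $B(x,r)$ in Lemma~\ref{lem-merge}. So if $\K^\circ(R/8,R)\ge\ell$, then
\[
\sum_x(\nu(x)-1)_+\ge cM\ell-CM^2\ge cM\ell/2.
\]
We apply Lemma~\ref{lem-merge} with $\delta=1/2$ and with $C_0\ell^{9/8}$ in place of $\ell$. Markov's inequality and the covering above give
\[
\tau_R(\ell)\le C\ell^{-1/8}+C_0\,\tau_{R/8}(\ell^{9/8}).
\]
By induction on $R$, we get $\tau_R(\ell)\le\ell^{-1/16}$ for all $\ell$ larger than a constant.
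\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-four}(i)]
Let $M$ be large, let $M'$ be a power of two of order $M^{1-\delta}$, and set $R=Mr/2$. We have $\K(M'r,R)\le\K(s,2s)$ for every intermediate scale $s$. By Lemma~\ref{lem-tight} and Corollary~\ref{cor-scales}, there is $\ell=\ell(\delta)$ with $\Pb(\K(M'r,R)>\ell)\le CM^{-2}$. For $x\in r\Z^2\cap B(M'r/2)$, the event $\A(x,r,Mr;a,a)$ implies $\nu(x)\ge2$. Averaging over $x$ and using Lemma~\ref{lem-merge} with $M'$, we get
\[
\Pb(\A_0(r,Mr))\le C\ell(M')^{-2+\delta}+CM^{-2}\le CM^{-2+3\delta}.\qedhere
\]
\end{proof}

\subsection{Nearby levels: proof of Proposition~\ref{prop-four}(ii)}

Let $b=a+\eps$. We will show that $b$-open paths are joined at level $a$ to nearby $a$-open paths. We choose, in this order, a large $D\ge8M$, a small negative power of two $\mu$, and a small $\eps$. Below, ``joined'' always means joined by an $a$-open path.

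\medskip
\noindent{\bf Step 1: shadows.} A \emph{shadow} of a path $P\subseteq B(y,R)$ is an $a$-open path in $B(y,R)$ at Hausdorff distance at most $\mu R$ from $P$. Partition the box into $O(\mu^{-2})$ cells of diameter at most $\mu R$. For each set of cells, consider the event that some open path in the box meets exactly these cells. This event increases with the level, and by \eqref{eq-CM} its probabilities at levels $a$ and $b$ differ by at most $C\eps$. Hence
\begin{equation}\label{eq-shadow}
\Pb(\text{some $b$-open path in $B(R)$ has no shadow})\le C_\mu\eps.
\end{equation}
Call $B(y,R)$ \emph{bad} if some $b$-open crossing of $A(y,R/2,R)$ is not joined in $B(y,R)$ to any shadow of it. Let $p(R)=\Pb(B(R)\text{ is bad})$. If $\mu R<1$, a shadow has the same vertices as the path, so $p(R)\le C_\mu\eps$.

\medskip
\noindent{\bf Step 2: joining shadows on consecutive scales.} Suppose that $\mu R\ge1$, and put $r=R/D$ and $s=4\mu R$. Call $B(R)$ \emph{regular} if both of the following hold:
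\begin{itemize}
\item every $b$-open path in $B(R)$ has a shadow;
\item fewer than $r/(8s)$ points $z\in s\Z^2$ with $B(z,r/16)\subseteq B(R)$ satisfy $\A(z,s,r/16;a,a)$.
\end{itemize}
By \eqref{eq-shadow}, part (i) with $\delta=1/2$, and Markov's inequality,
\[
\Pb(B(R)\text{ is not regular})\le C_\mu\eps+C\mu^{-2}(\mu D)^{3/2}\mu D=C_\mu\eps+C\mu^{1/2}D^{5/2}.
\]
We choose $\mu$ and $\eps$ so that this is at most $D^{-10}/2$.

\emph{Claim.} Let $B(R)$ be regular, and let $P$ be a $b$-open path in it with a shadow $Q$. Suppose that $P$ contains a crossing $P'$ of $A(y,r/2,r)$, where $B(y,2r)\subseteq B(R)$ and $B(y,r)$ is not bad. Then $P$ is joined to $Q$ in $B(y,2r)$.

Indeed, $P'$ is joined in $B(y,r)$ to a shadow $Q'$, which is within Hausdorff distance $\mu r$ of $P'$. Both $Q$ and $Q'$ have diameter at least $r/4$, and $Q'$ lies within distance $s/2$ of $Q$. At least $r/(8s)$ points $z\in s\Z^2$ are within $s/2$ of $Q'$. For each of them, $Q$ and $Q'$ both contain crossings of $A(z,s,r/16)\subseteq B(y,2r)$. By regularity these crossings are joined for at least one $z$. This proves the claim.

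\medskip
\noindent{\bf Step 3: bad boxes are rare.} Suppose that $B(R)$ is regular and bad. Take a crossing that witnesses badness, and choose $y_1,y_2\in r\Z^2$ within $r/2$ of points where it meets $\partial B(5R/8)$ and $\partial B(7R/8)$. By the claim, $B(y_1,r)$ and $B(y_2,r)$ are both bad. Lemma~\ref{lem-dec} with $m=J=2$ and $L=D/8$ gives
\[
p(R)\le\tfrac12D^{-10}+CD^4\big(p(R/D)^{3/4}+e^{-cD}\big)^2.
\]
Since $D$ is large, induction yields $p(R)\le D^{-10}$ for all $R$.

\medskip
\noindent{\bf Step 4: conclusion.} We bound $\Pb(\A_\eps(r_0,R))$ for $R=Mr_0$, and may assume $M\ge64$. If $\mu R<1$, then outside an event of probability $C_\mu\eps$ no edge of $B(R)$ has $Y_e\in(a,b]$, and part (i) applies.

Otherwise, outside an event of probability $CD^{-8}\le CM^{-2}$, the box $B(R)$ is regular and contains no bad box $B(y,r)$ with $y\in r\Z^2$. Note that $\mu R\le r\le r_0/8$. Let $P_1,P_2$ witness $\A_\eps(r_0,R)$. For $i=1,2$, let $Q_i$ be a shadow in $B(R)$ of a subpath of $P_i$ crossing $A(2r_0,R/2)$. Then $Q_i$ lies in $A(r_0,R)$ and contains a crossing of $A(4r_0,R/4)$. By the claim, it is joined to $P_i$ within $A(r_0,R)$. Hence $Q_1$ and $Q_2$ are not joined in $A(r_0,R)$, and $\A_0(4r_0,R/4)$ occurs. Part (i) completes the proof.\qed

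\subsection{Separated levels: proof of Proposition~\ref{prop-four}(iii)}

We work with $\phi_k+c$ for any $c\in\R$ and $2^k\ge Mr$. Define
\[
G=\max_{P_1,P_2}\min\Big\{-\max_{e\in P_1\cup P_2}Y_e,\ \min_Q\max_{e\in Q}Y_e\Big\},
\]
where $P_1,P_2$ are disjoint crossings of $A(r,Mr)$ and $Q$ is a path joining them in the annulus. Then $G$ is $1$-Lipschitz in the supremum norm of the field, and
\[
\{G>0\}\subseteq\A(0,r,Mr;0,0),\qquad\A(0,r,Mr;-\tfrac14,\tfrac14)\subseteq\{G\ge\tfrac14\}.
\]

Let $s_i=r(4L)^i$ for $0\le i<m$, where $m=\lfloor\log M/\log(4L)\rfloor$. Let $f_i$ be a bump function with values in $[0,1]$, equal to one on $A(s_i,2s_i)$ and supported in $A(s_i/2,4s_i)$. Call $i$ \emph{useful} if $(0,s_i)$ is $T$-good and $|\N(f_i)|\le T$. The $f_i$ have disjoint supports, so \eqref{eq-norm} gives $\E\exp(c\sum_i\N(f_i)^2)\le2^m$. Combine this with Lemmas~\ref{lem-dec} and \ref{lem-good}, taking first $L$ and then $T$ large. We find that the event $\Omega$ that at least $m/2$ indices are useful satisfies
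\[
\P(\Omega^c)\le2^m(Ce^{-cL})^{m/4}+2^me^{-cT^2m/4}\le CM^{-4}.
\]

For $0<t\le m$ let $\Xi=\exp(t\min\{G_+,1/4\})-1$, so that $0\le\Xi\le M$. If $G>0$ and $i$ is useful, adding $Tf_i$ destroys all $0$-open crossings, and hence makes $\Xi$ vanish. Integrate the derivative of $\Xi$ along this shift, and note that the Cameron--Martin density is bounded when $|\N(f_i)|\le T$. This gives
\[
\E[\Xi;\ i\text{ is useful}]\le C_2\,\E|\partial_{f_i}\Xi|
\]
for a constant $C_2\ge1$. Because the supports are disjoint, $\sum_i|\partial_{f_i}\Xi|\le t(\Xi+\1_{G>0})$ almost surely. Summing over $i$ with $t=m/(4C_2)$, we get $\E[\Xi;\Omega]\le\frac12\E\Xi+\frac12\P(G>0)$. Therefore
\[
(e^{t/4}-1)\,\P(G\ge\tfrac14)\le\E\Xi\le\P(G>0)+2M\P(\Omega^c)\le C_\delta M^{-2+\delta}.
\]
For large $M$ we have $t\ge c\log M$, so it remains to take $\delta$ small.\qed

\section{Bottlenecks of open paths}

In this section we show that an open path can be pushed far below its level, except at very few edges.

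\begin{prop}\label{prop-bottle}
For any $\kappa,\delta\in(0,1)$ and $\chi>0$ there is $\gamma>0$ such that the following holds with probability $1-O(N^{-\chi})$. Let $g$ be admissible, let $\lambda\in\R$, and let $P\subseteq V_N$ be a path of diameter $d$ that is $\lambda$-open for $\phi_n+g$. Then there is a self-avoiding $\lambda$-open path $\Gamma$ with the same endpoints, lying within distance $\kappa d$ of $P$, all but at most $N^\delta$ of whose edges are $(\lambda-\gamma n)$-open.
\end{prop}

\begin{proof}
It suffices to prove this with $N^{5\delta}$ in place of $N^\delta$. Let $J=\lceil(\chi+3)/\delta\rceil$. Take $L$ large, and put $M=L^{\lceil10/\delta\rceil}$, $\Lambda=LM$ and $\rho_i=2\Lambda^i$. By Proposition~\ref{prop-four}(ii), we can fix $L$ and $\eps>0$ so that Lemma~\ref{lem-dec} gives a factor at most $\Lambda^{-2+\delta}$ for each event of type $\A_{4\eps}(\rho_i,M\rho_i)$, when used with multiplicity $J$ and separation $L/2$.

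For a power of two $D\in[2,N]$, let $m$ be the largest index with $\rho_m\le D$. We call $x$ a \emph{$D$-bottleneck} if there are $a_0\le\dots\le a_m$ in $\eps\Z\cap[-n^2,n^2]$, with $a_m-a_0\le\gamma n+\eps$, such that the field $\phi_n$ satisfies
\begin{equation}\label{eq-bottle}
\A(x,\rho_i,M\rho_i;\,a_i+2\eps,\,a_i-2\eps)\qquad\text{for every $i<m$ with }a_i=a_{i+1}.
\end{equation}

\noindent{\bf Step 1: there are few bottlenecks.} Let $x_1,\dots,x_J$ lie in a box of radius $D$, and put $d_j=\min\{D,\min_{j'<j}|x_j-x_{j'}|\}$. We keep the annulus $A(x_j,\rho_i,M\rho_i)$ if $\rho_{i+1}\le d_j/4$ and no distance $|x_j-x_{j'}|$ lies in $[\rho_i/4,4\rho_{i+1}]$. At least $\log_\Lambda(1+d_j)-CJ$ annuli are kept around $x_j$.

Let $(j,i)\ne(j',i')$ index two kept annuli, with $i'\le i$. We check that the first annulus is disjoint from $B(x_{j'},\rho_{i'+1}/2)$, as Lemma~\ref{lem-dec} requires. This is clear if $j=j'$ or if $|x_j-x_{j'}|>4\rho_{i+1}$. In the remaining case $|x_j-x_{j'}|<\rho_i/4$. This forces $j'>j$, and then $\rho_{i'+1}\le|x_j-x_{j'}|/4$. So the box lies in $B(x_j,\rho_i/2)$.

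A sequence $(a_i)$ has at most $\gamma n/\eps+1$ jumps. We choose $\gamma$ so small that, for large $N$, there are at most $N^\delta$ such sequences and $\Lambda^{2\gamma n/\eps}\le N^\delta$. Summing over one sequence for each point and applying Lemma~\ref{lem-dec}, we get
\[
\P(x_1,\dots,x_J\text{ are $D$-bottlenecks})\le CN^{2\delta J}\prod_j(1+d_j)^{-2+\delta}.
\]
Now sum over $x_J,\dots,x_1$ in turn. The number of $D$-bottlenecks in the box has $J$-th moment at most $CN^{3\delta J}$. Thus, with probability $1-O(N^{-\chi})$, for every $D$, each box of radius $D$ centered in $V_{4N}$ contains at most $N^{4\delta}$ of the $D$-bottlenecks. We work on this event and assume \eqref{eq-crude}. The rest of the proof is deterministic.

\medskip
\noindent{\bf Step 2: choice of the path.} If $d\le n^5$, we take the loop erasure of $P$. Otherwise, by decreasing $\lambda$ we may assume that $\lambda=\max_{e\in P}Y_e(\phi_n+g)$. Define
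\[
g'=g+\frac{n^3}{\kappa d}\dist(\cdot,P),\qquad Y'_e=Y_e(\phi_n+g').
\]
Let $\mathcal T$ be a minimal spanning tree of $V_{4N}$ for the weights $Y'$, and let $\Gamma$ be its path between the endpoints $u,v$ of $P$. If an edge $e$ is removed from $\mathcal T$, every lattice edge between the two resulting components has weight at least $Y'_e$. Hence $\max_\Gamma Y'\le\max_PY'=\lambda$. Since $g'\ge g$, the path $\Gamma$ is $\lambda$-open. Since $\phi_n+g$ oscillates by $O(n^2)$ on $V_{4N}$, the path $\Gamma$ stays within $\kappa d$ of $P$. It remains to count the edges of $\Gamma$ with $Y'_e>\lambda-\gamma n$.

\medskip
\noindent{\bf Step 3: high edges are bottlenecks.} Let $e$ be such an edge and $x$ one of its endpoints. We show that $x$ is a $D$-bottleneck whenever $D\le\min\{d/n^4,\dist(x,\{u,v\})\}$. The function $g'$ oscillates by $O(1/n)$ on $B(x,D)$. Thus $|Y'-Y(\phi_n)-g'(x)|\le\eps$ on all edges of this box.

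Let $\Gamma_i$ be the maximal subpath of $\Gamma$ in $B(x,\rho_i)$ that contains $e$. Let $b_i$ be the maximum of $Y'$ on $\Gamma_i$, attained at an edge $e_i$. The $b_i$ are nondecreasing and lie in $(\lambda-\gamma n,\lambda]$. Removing $e_i$ splits $\Gamma_{i+1}$ into two paths, each of which contains a crossing of $A(x,\rho_i,M\rho_i)$ with weights at most $b_{i+1}$. These crossings lie in different components of $\mathcal T\setminus\{e_i\}$, so no path with weights less than $b_i$ joins them. Hence \eqref{eq-bottle} holds with $a_i=\eps\lfloor(b_i-g'(x))/\eps\rfloor$.

For each $x$ we use the largest permitted $D$, ignoring the bounded number of $x$ within distance one of $\{u,v\}$. The vertices assigned to each value of $D$ are covered by boxes of radius $D$, with $O(n^8)$ boxes in total. By Step 1 there are at most $Cn^8N^{4\delta}\le N^{5\delta}$ high edges.
\end{proof}

\section{Effective resistances of level sets}

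We build flows from random paths, as in \cite{BDG}. The field is regarded as fixed, and $\mathbf P$ denotes auxiliary randomness. For a random finite subgraph $\pi$ of $\Z^2$ and a weight $w>0$, define the \emph{energy}
\[
\En(\pi;w)=\sum_xw(x)\,\mathbf P(x\in\pi)^2.
\]
We use three elementary facts.
\begin{itemize}
\item[(E1)] Energy is monotone under inclusion, and its square root is subadditive under unions.
\item[(E2)] If $\pi$ always contains a path from $u$ to $v$ in a graph $\mathcal G\subseteq\Z^2$, then $R_{\mathcal G}(u,v)\le4\En(\pi;1)$. This is Thomson's principle applied to the averaged flow.
\item[(E3)] If $y,y'$ are neighbors in $2s\Z^2$, then any circuits in $A(y,s,2s)$ and $A(y',s,2s)$ intersect. Indeed, their closed interiors meet and are not nested. Thus, given a random circuit $\pi$ of the lattice $2s\Z^2$ at distance more than $4s$ from the origin, and independent random circuits $\pi_y$ in $A(y,s,2s)$, the union $\bigcup_{y\in\pi}\pi_y$ contains a circuit around the origin. By bounded overlap, its energy is at most $C\sum_y\mathbf P(y\in\pi)^2\En(\pi_y;w)$.
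\end{itemize}

The main estimate of this section is the following.

\begin{prop}\label{prop-circ}
For any $\gamma,\delta\in(0,1)$ the following holds w.o.p. For all $y\in V_{4N}$ and $0\le k\le n$, there is a random circuit $\pi_{y,k}$ in $A(y,2^k,2^{k+1})$ on which $|\phi_k|\le\gamma n$, such that $\En(\pi_{y,k};1)\le N^\delta$.
\end{prop}

\subsection{Proof of Theorem~\ref{thm-main}}

Fix $\chi>0$, and take $\gamma$ from Proposition~\ref{prop-bottle}, applied with $\kappa/2$. We work on the event of that proposition, on \eqref{eq-crude}, and on the event of Proposition~\ref{prop-circ} with $\gamma/4$ in place of $\gamma$. Write $\varphi=\phi_n+g$.

The path $\Gamma$ consists of at most $N^\delta$ single edges and at most $N^\delta+1$ paths that are $(\lambda-\gamma n)$-open. Let $P'$ be one of the latter, with diameter $d'\le2d$. We claim that its endpoints are at resistance at most $N^{2\delta}$ in the graph of $\lambda$-open edges within distance $d'/n$ of $P'$. Given this claim, the triangle inequality for resistances and \eqref{eq-NW} prove the theorem, since $\delta$ and $\chi$ are arbitrary.

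The claim is trivial if $d'\le n^3$. Otherwise let $k_*$ be maximal with $2^{k_*}\le d'/n^2$. Take $x\in P'$ and $k\le k_*$. The path $P'$ crosses $A(x,2^k,2^{k+1})$, so it meets every realization of $\pi_{x,k}$. At a meeting point we have $\varphi-\phi_k\le\lambda-3\gamma n/4$. The function $\varphi-\phi_k$ oscillates by $o(n)$ on $B(x,20\cdot2^k)$, so it is at most $\lambda-2\gamma n/3$ throughout that box. It follows that $\pi_{y,k}$ is $\lambda$-open whenever $\dist(y,P')\le10\cdot2^k$. It also follows that all edges of $B(x,12)$ are $\lambda$-open.

For an endpoint $u$ of $P'$, let $S_k(u)$ be the union of the $\pi_{y,k}$ over $y\in2^{k+1}\Z^2\cap B(u,10\cdot2^k)$. It is connected by (E3). It also meets $S_{k+1}(u)$. Indeed, the circuit of $S_{k+1}(u)$ whose center is nearest to $u$ lies in $B(u,6\cdot2^k)$ and has diameter at least $2^{k+2}$, so it crosses one of the annuli used in $S_k(u)$.

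Now take the union of the following sets:
\begin{itemize}
\item the boxes $B(u,12)\supseteq S_0(u)$ and the sets $S_k(u)$ with $k\le k_*$, for both endpoints $u$;
\item the circuits $\pi_{y,k_*}$ for $y\in2^{k_*+1}\Z^2$ within distance $10\cdot2^{k_*}$ of $P'$.
\end{itemize}
This is a connected $\lambda$-open graph containing both endpoints. It involves $O(n^4)$ circuits, so by (E1) its energy is at most $Cn^8N^\delta$. The claim follows from (E2).\qed

\subsection{Exponential weights}

For $l<k\le n$ we write
\[
\Delta(y)=(\phi_k-\phi_l)(2^{l+1}y)\quad\text{for }y\in\Z^2,\qquad m=2^{k-l-1}.
\]

\begin{lemma}\label{lem-linear}
Fix $t\in\R$ and $\delta>0$. With probability $1-o(1)$, uniformly in $k-l\ge n^{1/5}$, there is a random circuit $\pi$ in $A(m,2m)$ with $\En(\pi;e^{t\Delta})\le N^\delta$.
\end{lemma}
\begin{proof}
Extend $\xi_j$ to a stationary Gaussian field on $\R^2$ with spectral density $s_j=(2\pi)^{-2}|\hat q_j|^2\1_{[-\pi,\pi]^2}$. By (L1) and (L2), we have $\int|\theta|^2s_j\le C4^{-j}$, and $|\nabla s_j|\le C8^j$ inside the square. In particular, $\var(\Delta(y)-\Delta(y'))\le C|y-y'|^2$ for $y,y'\in\R^2$.

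Let $\mathcal R(a,b)$ be the least energy, for the weight $e^{t\Delta}$, of a random left-right crossing of $[0,a]\times[0,b]$. Below we replace paths by lattice paths at bounded distance from them. This changes the logarithm of the energy by at most $C(1+\Omega)$, where $\Omega$ is the largest increment of $\Delta$ over $O(N^2)$ deterministic pairs of points at bounded distance. Note that $\E\Omega\le C\sqrt n$.

Fix a small $\eps>0$, and put $a=m/2$ and $b=\lceil(1+\eps)a\rceil$.

\emph{Duality.} Give each edge the resistance $e^{t\Delta}$, evaluated at one of its endpoints. By Thomson's principle and the decomposition of the unit current into paths, $\mathcal R(b,a)$ is within a factor $e^{C(1+\Omega)}$ of the left-right effective resistance. The reciprocal of the latter is the top-bottom resistance of the planar dual with reciprocal edge resistances. The law of $\Delta$ is invariant under rotation by $\pi/2$ and under a change of sign, so
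\begin{equation}\label{eq-dual}
\E\log\mathcal R(b,a)+\E\log\mathcal R(a,b)\le C\sqrt n.
\end{equation}

\emph{Stretching.} The linear map $S=\operatorname{diag}(b/a,a/b)$ sends $[0,a]\times[0,b]$ onto $[0,b]\times[0,a]$. The field $\xi_j\circ S$ has spectral density $s_j\circ S^{-1}$. Using a common white noise in Fourier space, we couple it with a copy $\xi_j'$ of $\xi_j$ so that at each point the difference has variance
\[
\int\Big(\sqrt{s_j}-\sqrt{s_j\circ S^{-1}}\Big)^2\le\int|s_j-s_j\circ S^{-1}|\le CD^{-2}+C\eps D^3\qquad\text{if }2^j\ge D.
\]
The two terms come from $|\theta|>D2^{-j}$ and from $|\theta|\le D2^{-j}$, respectively. Take $D=\eps^{-1/5}$ and sum over $j$. For large $N$ we obtain a copy $\Delta'$ of $\Delta$ with $\var(\Delta'(y)-\Delta(Sy))\le C\eps^{2/5}n$. The expected maximum of this difference over the lattice points of the rectangle is at most $C\eps^{1/5}n$. Mapping an optimal random crossing for $\Delta'$ by $S$, we deduce that
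\[
\E\log\mathcal R(b,a)\le\E\log\mathcal R(a,b)+C\eps^{1/5}n.
\]
With \eqref{eq-dual}, this gives $\E\log\mathcal R(b,a)\le C\eps^{1/5}n$.

\emph{Gluing.} The variable $\log\mathcal R(b,a)$ is $|t|$-Lipschitz in the supremum norm of $\Delta$. By the Gaussian Poincar\'e inequality its variance is $O(n)$. So for small $\eps$ we have $\mathcal R(b,a)\le N^{\delta/2}$ with probability $1-o(1)$. Long crossings of two $b\times a$ rectangles offset horizontally by $b-a$ are linked by any vertical crossing of their common square, and a rotated rectangle supplies one. Thus the long crossings of $O(1/\eps)$ suitable rectangles contain a circuit in $A(m,2m)$. We conclude by (E1).
\end{proof}

\begin{lemma}\label{lem-block}
There is $C_*$, depending only on $K$, with the following property. Fix $t\in\R$ and $b,\delta\in(0,1)$, and let $n^{1/4}\le k-l\le bn$. Then w.o.p.\ there is a random circuit $\pi$ in $A(5m/4,7m/4)$ on which $|\Delta|\le C_*bn$, such that $\En(\pi;e^{t\Delta})\le N^\delta$.
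\end{lemma}
\begin{proof}
Let $k'=k-\lceil2\log_2n\rceil$, and define $\Delta'$ and $m'$ with $k'$ in place of $k$. Call $z\in2m'\Z^2$ \emph{favorable} if $|\Delta'|\le C_*bn/2$ on $B(z,2m')$, and $A(z,m',2m')$ carries a random circuit of energy at most $N^{\delta/2}$ for the weight $e^{t\Delta'}$.

The box has $O(4^{bn})$ points and $\var\Delta'(y)\le Kbn$. So for large $C_*$, a union bound and Lemma~\ref{lem-linear} show that $z$ is favorable with probability $1-o(1)$. By (L1), favorable sites form a percolation with bounded range of dependence. Also $m/m'$ is of order $n^2$. By a Peierls argument, outside an event of probability $e^{-cn^2}$ there is a circuit of favorable sites in $A(4m/3,5m/3)$. We glue the corresponding $O(n^4)$ circuits by (E3). Finally, $|\Delta-\Delta'|\le n^{2/3}$ by \eqref{eq-crude}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-circ}}

Let $Q=10/\gamma^2$ and $w(h)=\exp(Qh^2/n)$. Let $J$ be a large integer and $b=2/J$. We prove the following statement by induction on $i=0,\dots,J$.

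\medskip
\noindent$(\mathrm S_i)$ \emph{For all fixed $H,\delta'>0$ the following holds w.o.p. For all $k\le\min\{n,\,n^{1/4}+in/J\}$ and $|h|\le Hn$, there is a random circuit $\pi$ in $A(2^k,2^{k+1})$ with}
\[
\En\big(\pi;w(h+\phi_k)\big)\le w(h)\exp\big(iQC_*^2b^2n+\delta'n\big).
\]

By stationarity and a union bound, $(\mathrm S_i)$ may be used at polynomially many centers at once. For $k\le n^{1/4}$ we take $\pi=\partial B(2^k)$, which has $N^{o(1)}$ vertices, and use \eqref{eq-crude}. This proves $(\mathrm S_0)$.

For the inductive step let $k>n^{1/4}$ and $l=\max\{0,k-\lceil n/J\rceil\}$. Put $t=2Qh/n$. We apply Lemma~\ref{lem-block} to a sufficiently fine finite net of values of $t$ in $[-2QH,2QH]$. Since $|\Delta|\le C_*bn$ on the circuits it provides, we obtain w.o.p., for all $h$ at once, such a circuit $\pi$ with $\En(\pi;e^{t\Delta})\le e^{\delta'n/4}$. On this circuit,
\begin{equation}\label{eq-taylor}
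w(h+\Delta(y))\le w(h)\,e^{t\Delta(y)}\exp(QC_*^2b^2n).
\end{equation}
For each $y$ that $\pi$ may visit, apply $(\mathrm S_{i-1})$ at the center $2^{l+1}y$, with scale $l$, height $h+\Delta(y)$ and error $\delta'/4$. Call the resulting circuit $\pi_y$. By \eqref{eq-crude}, on $\pi_y$ we have $h+\phi_k=h+\Delta(y)+\phi_l+O(n^{2/3})$, and both sides are $O(n^{7/6})$. So the two corresponding weights differ by a factor $\exp(O(n^{5/6}))$, and
\[
\En\big(\pi_y;w(h+\phi_k)\big)\le w(h+\Delta(y))\exp\big((i-1)QC_*^2b^2n+\delta'n/2\big).
\]
Combining this with \eqref{eq-taylor} and (E3) proves $(\mathrm S_i)$.

We now use $(\mathrm S_J)$ with $h=0$. Since $Jb^2=4/J$, we can choose $J$ and $\delta'$ so that $\En(\pi;w(\phi_k))\le N^\delta/4$. A vertex with $|\phi_k|>\gamma n$ then belongs to $\pi$ with probability at most $N^{\delta/2}e^{-5n}$. There are $O(N^2)$ vertices, so $\pi$ avoids all such vertices with probability at least $1/2$. Conditioning on this event multiplies the energy by at most $4$. As $w\ge1$, the proposition follows.\qed

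\section{Percolation of the free field and the loop soup}

We first place the GFF in our framework. Decompositions by polynomials in the Laplacian, such as the one below, are due to Bauerschmidt \cite{Bau}. Versions with finite-range white noise kernels appear in \cite{Sch}.

\begin{lemma}\label{lem-gff}
There is a regular decomposition, and a coupling with $\eta_N$, such that for each $\beta<1$ the following holds w.o.p. On $V_{\beta N}$ we have $\eta_N=\phi_n+g$, where $g$ is admissible and $|g|\le n^{2/3}$.
\end{lemma}
\begin{proof}
Define $\vartheta\in[0,\pi/2]$ by $z=\sin^2\vartheta=\frac12(\sin^2\frac{\theta_1}2+\sin^2\frac{\theta_2}2)$. The full-plane GFF, defined modulo constants, has spectral density $1/(8z)$. Let $F_m=\sin^2(m\vartheta)/(m^2z)$. This is a polynomial in $z$ of degree $m-1$, with $F_1=1$ and $F_{2m}=F_m\cos^2(m\vartheta)$. For $m=2^k$ set
\[
|\hat q_k|^2=\frac{F_m^3-F_{2m}^3}{8z}=\frac{m^2F_m^4}{8}\big(1+\cos^2(m\vartheta)+\cos^4(m\vartheta)\big).
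\]
For even $m$, the function $\cos(m\vartheta)$ is a polynomial in $z$, while $\cos^2\vartheta=\frac18\sum_{j=1,2}|1+e^{i\theta_j}|^2$. So the right side is a sum of squared moduli of trigonometric polynomials with real coefficients and degree $O(m)$. This defines $q_k$ and gives (L1).

The bound $F_m\le\min\{1,1/(m^2z)\}$ gives $|\hat q_k|^2\le C4^k(1+2^k|\theta|)^{-8}$, and hence (L2). The sum in (L3) equals $(1-F_{2m}^3)/(8z)$. Since $F_{2m}\le\cos^2(m'\vartheta)$ for every power of two $m'\le m$, we have $1-F_{2m}\ge c\min\{1,m^2z\}$. This gives (L3).

Thus $\phi_\infty=\phi_n+\psi$ is the full-plane GFF, where $\psi=\sum_{k>n}(\xi_k-\xi_k(0))$. The gradient of $\psi$ has variance $O(N^{-2})$. Let $\mathfrak h$ denote harmonic extension from $\partial V_N$. Then $\phi_\infty-\mathfrak h\phi_\infty$ has the law of $\eta_N$, so we take $g=\psi-\mathfrak h\psi-\mathfrak h\phi_n$. By \eqref{eq-crude} and the gradient estimate for harmonic functions, w.o.p.\ $|\nabla g|\le Cn^{7/6}/N$ on $V_{\beta N}$. Harmonic measure from $x\in V_{\beta N}$ gives mass $O(1/N)$ to each boundary point, so $\var\mathfrak h\xi_k(x)\le C2^k/N$. Hence $\var g(x)\le C$, and w.o.p.\ $|g|\le n^{2/3}$ on $V_{\beta N}$. Extend $g$ to $\Z^2$ by projecting onto $V_{\beta N}$.
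\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-gff} and Corollary~\ref{cor-walk}]
Apply Lemma~\ref{lem-gff} with $(1+\beta)/2$ and Theorem~\ref{thm-main} with $\kappa=(1-\beta)/4$. This proves Theorem~\ref{thm-gff}.

Let $\tau$ be the hitting time in the corollary. Its mean is at most $R_{N,\lambda}(u,\partial B(u,d))$ times the sum of the degrees in $B(u,d)$ (see \cite[Chapter 2]{LP}), which gives the upper bound. By the Varopoulos--Carne inequality \cite{Carne}, the walk is at a given vertex of $\partial B(u,d)$ at time $t$ with probability at most $4e^{-d^2/(2t)}$. Hence $\mathbf P(\tau\le t)\le32dt\,e^{-d^2/(2t)}$. Taking $t=d^2/(8\log d)$ gives the lower bound.
\end{proof}

\begin{remark}
The same proof works for every $\sigma$. For $\sigma=1$ it gives Theorem~\ref{thm-gff} for level sets on the metric graph. By Lupu's coupling \cite{Lupu}, the theorem then holds for all clusters of the critical loop soup on the metric graph.
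\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm-soup}]
Take $\sigma^2=8$ and let $\mathcal O=\{e:Y_e(\eta_N)<-2\}$. Two facts are proved in \cite[Section 4]{DL}. First, $\mathcal L_{1/2,N}$ stochastically dominates $\mathcal O$. Second, $\mathcal O$ connects $\partial V_{\alpha N}$ to $\partial V_{\beta N}$ with probability bounded below (this is stated there for one of the two signs of the field, which is equivalent by symmetry). A crossing in $\mathcal O$ is $\lambda$-open for some $\lambda<-2$. By Theorem~\ref{thm-gff} for this $\sigma$, w.o.p.\ its endpoints are at resistance at most $N^\delta$ in $\mathcal O$. Rayleigh monotonicity completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-disjoint}]
We take $\sigma=0$ and use the coupling of Lemma~\ref{lem-gff}.

\medskip
\noindent{\bf Step 1: the upper bound.} Take $\gamma$ from Proposition~\ref{prop-bottle}, for a small $\kappa$ and an arbitrary $\chi$. Consider the four sides of a square in the middle of the annulus, each slightly prolonged at both ends. Chaining circuits from Proposition~\ref{prop-circ} with $2^k$ of order $\kappa N$, we find four paths that follow these segments within distance $O(\kappa N)$ and on which $|\eta_N|\le\gamma n/4$.

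Apply Proposition~\ref{prop-bottle} to $-\eta_N$ at level $\gamma n/4$. It replaces the four paths by nearby ones with the same endpoints, on which $\eta_N\ge3\gamma n/4>\lambda$ except at $8N^\delta$ vertices in total. Their union contains a circuit in the annulus. Every crossing meets this circuit, so $\mathcal M_{N,\lambda}\le8N^\delta$.

\medskip
\noindent{\bf Step 2: a consequence of Proposition~\ref{prop-four}(iii).} Let $M$ be a large fixed power of $L$, with $L$ large. Put $\Lambda=LM$ and $\rho_i=2\Lambda^i$, and let $m$ be maximal with $\rho_m\le N/n^3$. Lemma~\ref{lem-dec} then gives a factor at most $\Lambda^{-2-c_1}$ for each event of type $\A_{-1/2}(\rho_i,M\rho_i)$, where $c_1\in(0,1)$ does not depend on $L$. We may assume $\Lambda^{c_1/4}\ge2$.

Let $E$ be the event that, for some $z\in V_N$ and some $a\in\frac18\Z\cap[-n^2,n^2]$, the field $\phi_n$ satisfies $\A(z,\rho_i,M\rho_i;a-\frac12,a)$ for all but at most $c_1m/10$ indices $i<m$. Since $\Lambda^m=N^{1-o(1)}$,
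\[
\P(E)\le CN^2n^2\,2^m\Lambda^{-(2+c_1)(1-c_1/10)m}\longrightarrow0.
\]

\noindent{\bf Step 3: a small cut forces $E$.} By \cite{DL}, with probability bounded below there is a self-avoiding path $P$ in $\mathcal H_{N,\lambda-1}$ that crosses the annulus between $\partial V_{\alpha N/2}$ and $\partial V_{(1+\beta)N/2}$. Suppose that this happens and that $\mathcal M_{N,\lambda}\le\ell$. By Menger's theorem, some set $S$ of at most $\ell$ vertices of the original annulus meets all of its $\lambda$-open crossings.

The set $P\setminus S$ consists of at most $\ell+1$ segments. Color a segment red if it is joined to the first segment in $\mathcal H_{N,\lambda}\setminus S$, and blue otherwise. The first segment is red, the last is blue, and both have diameter of order $N$.

Call a segment $i$-long if its diameter is at least $2M\rho_i$. For $i=m-1,\dots,0$ in turn, choose a red $i$-long segment followed by a blue one, with no $i$-long segment between them. We can do so in such a way that the stretches of $P$ between the chosen pairs are nested. Let $z$ be a vertex common to all these stretches. Both segments chosen at step $i$ come within distance $\Sigma_i$ of $z$, where $\Sigma_i$ is $2(\ell+1)$ plus the sum of the diameters of all segments that are not $i$-long.

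Summing a geometric series for each segment gives $\sum_i\Sigma_i/\rho_i\le CM(\ell+1)$. So for all but $CM(\ell+1)$ indices $i$, we have $\Sigma_i\le\rho_i$ and $S\cap A(z,\rho_i,M\rho_i)=\emptyset$. For these $i$ the annulus has two $(\lambda-1)$-open crossings that are not joined in it at level $\lambda$.

The function $g$ oscillates by $o(1)$ on $B(z,\rho_m)$. Choose $a\in\frac18\Z$ with $\frac18\le\lambda-g(z)-a\le\frac14$. Then $\phi_n$ satisfies $\A(z,\rho_i,M\rho_i;a-\frac12,a)$ for the same indices $i$. If $\ell=c\log N$ with $c$ small, this means that $E$ occurs. By Step 2, the lower bound follows.
\end{proof}

\end{document}
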